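\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\eu}{\mathsf{e}}

\begin{document}
\title[Anti-self-dual ALE spaces]{Anti-self-dual ALE spaces with\\ prescribed group at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The groups at infinity of scalar-flat anti-self-dual ALE four-manifolds are classified, answering a question of Viaclovsky and Lock--Viaclovsky. Every finite subgroup of $\SO(4)$ acting freely on $S^3$ occurs, with exactly four exceptions. We also determine which groups occur on simply connected manifolds. As an application, an unobstructed anti-self-dual orbifold of positive Yamabe constant can be desingularized by manifolds of positive Yamabe constant if and only if it has no singularity of the four exceptional types. The new ALE spaces are not K\"ahler. They are built from scalar-flat K\"ahler orbifolds with a prescribed non-cyclic singularity, which we obtain by solving the $\mathrm{SU}(\infty)$ Toda equation.
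\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An oriented Riemannian four-manifold $(M,g)$ is \emph{anti-self-dual} if the self-dual half $\WW^+$ of its Weyl tensor vanishes. This condition is conformally invariant, and every scalar-flat K\"ahler surface satisfies it. Let $\DD$ be the linearization of $\WW^+$. For compact $M$, the second cohomology group of the anti-self-dual deformation complex is $H^2(M,g)=\ker\DD^*$, and $g$ is \emph{unobstructed} if this group is zero. We use the same terms for orbifolds, whose singularities will always be isolated.

When a noncollapsed sequence of anti-self-dual metrics of constant scalar curvature degenerates, quotient singularities form and scalar-flat ALE spaces bubble off \cite{TV}. Conversely, an ALE space can be used to remove a singularity by gluing \cite{KS}. A basic question is therefore which quotient singularities have an ALE space. This paper gives the complete answer.

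\begin{definition}
A \emph{space form group} is a finite subgroup $\Gamma\subset\SO(4)$ acting freely on $S^3$, taken up to conjugacy in $\SO(4)$. Its conjugate by an orientation-reversing isometry is written $\overline\Gamma$. A complete, connected, oriented four-manifold or orbifold is \emph{ALE with group $\Gamma$ at infinity} if the complement of a compact set has oriented coordinates in $(\RR^4\setminus B)/\Gamma$, with $B$ a ball, in which $\partial^k(g_{ij}-\delta_{ij})=O(r^{-\tau-k})$ for some $\tau>0$ and all $k\ge0$.
\end{definition}

A scalar-flat anti-self-dual ALE space with group $\Gamma$ has a smooth orbifold conformal compactification \cite[Proposition 12]{CLW}. This has positive Yamabe constant, and the added point has group $\overline\Gamma$. We call the ALE space unobstructed if its compactification is. In the other direction, let $(M,g)$ be a compact anti-self-dual orbifold of positive Yamabe constant, and let $G_p$ be the Green's function of the conformal Laplacian at a point with group $\Gamma$. Then the \emph{conformal blow-up} $(M\setminus\{p\},G_p^2g)$ is scalar-flat, anti-self-dual and ALE with group $\overline\Gamma$.

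For every space form group, $\Gamma$ or $\overline\Gamma$ lies in $\U(2)$, and both do if $\Gamma$ is cyclic \cite{Scott}. All the subgroups of $\U(2)$ are realized by K\"ahler metrics. This is due to Kronheimer for subgroups of $\mathrm{SU}(2)$ \cite{Kr}, to LeBrun and Calderbank--Singer for cyclic groups \cite{L88,CS}, and to Lock--Viaclovsky in general \cite{LVs}. In the cyclic case, the anti-self-dual deformations of these metrics were studied in \cite{LVc}.

If $\Gamma\subset\U(2)$ is not cyclic, an ALE space with group $\overline\Gamma$ cannot be K\"ahler. Viaclovsky asked whether anti-self-dual examples exist when $\Gamma$ is binary polyhedral \cite{V}. Lock and Viaclovsky extended the question to all non-cyclic $\Gamma$, and found examples with fundamental group $\ZZ_2$ when $\Gamma$ is of \emph{dihedral type}, meaning that its image in $\mathrm{PU}(2)=\SO(3)$ is dihedral \cite{LVq}. They left open all the groups of tetrahedral, octahedral and icosahedral type.

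Let $T^*,O^*,I^*\subset\mathrm{SU}(2)$ be the binary tetrahedral, octahedral and icosahedral groups, and let $\ZZ_7\subset\U(2)$ consist of scalar matrices.

\begin{definition}
The \emph{exceptional} groups are
\begin{equation}\label{four}
\overline{T^*},\qquad \overline{O^*},\qquad \overline{I^*},\qquad \overline{\ZZ_7\times I^*}.
\end{equation}
A space form group $\Gamma\subset\U(2)$ \emph{has a $D_4$ configuration} if the minimal resolution of $\CC^2/\Gamma$ contains a $(-2)$-curve which meets three other $(-2)$-curves.
\end{definition}

Our main result is the following classification.

\begin{theorem}\label{main}
Let $\Gamma$ be a space form group.
\begin{enumerate}
\item There is a scalar-flat anti-self-dual ALE manifold with group $\Gamma$ at infinity if and only if $\Gamma$ is not exceptional.
\item There is a simply connected one if and only if $\overline\Gamma$ is not a subgroup of $\U(2)$ with a $D_4$ configuration.
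\end{enumerate}
In both cases the manifold can be chosen to be unobstructed.
\end{theorem}

Thus the original question has a negative answer for $T^*$, $O^*$ and $I^*$, while the extended question has a positive answer for all the remaining groups except one of order $840$.

\begin{remark}
The obstruction is topological. Choe and Park showed that the four space forms given by \eqref{four} are the only ones which bound no smooth negative definite four-manifold \cite[Propositions 4.4 and 4.5]{CP}. Non-existence in part (1) follows quickly from their result, and we include the short argument. The main content of Theorem \ref{main} is that there is no further obstruction: \emph{$S^3/\Gamma$ is the boundary at infinity of a scalar-flat anti-self-dual ALE manifold whenever it bounds a negative definite manifold.}
\end{remark}

\subsection{Desingularization of orbifolds}
A \emph{desingularization} of a compact anti-self-dual orbifold $(M,g)$ is a sequence of closed anti-self-dual manifolds $(M_j,g_j)$ with two properties. The manifold $M_j$ is obtained by replacing a ball of radius $\epsilon_j\to0$ about each singular point with a compact manifold, and $g_j\to g$ smoothly on compact subsets of the regular part. We call it \emph{noncollapsed} if $\mathrm{Vol}(g_j)\to\mathrm{Vol}(g)$, the scalar curvatures are uniformly bounded below, and the Sobolev inequality $\|\phi\|_{L^4}\le C\|\phi\|_{W^{1,2}}$ holds with a uniform constant.

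\begin{theorem}\label{desing}
Let $(M,g)$ be a compact anti-self-dual orbifold.
\begin{enumerate}
\item If $g$ is unobstructed and no orbifold group is exceptional, then $(M,g)$ has a desingularization by unobstructed metrics. These have positive Yamabe constant if $g$ does.
\item If some orbifold group is exceptional, then $(M,g)$ has no noncollapsed desingularization, and none by metrics of positive Yamabe constant.
\end{enumerate}
\end{theorem}

Part (2) applies, for instance, to the compactifications of Kronheimer's spaces of types $E_6$, $E_7$ and $E_8$, which are unobstructed and have positive Yamabe constant.

\subsection{K\"ahler orbifolds with a non-cyclic singularity}
To realize $\overline\Gamma$ at infinity, we must find a compact orbifold whose only singular point has group $\Gamma$. The key step is to produce this point in the \emph{interior} of a K\"ahler orbifold whose other singularity, and whose end, are simpler.

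\begin{theorem}\label{kahler}
Let $\Gamma\subset\U(2)$ be a non-cyclic space form group with no $D_4$ configuration. There is a scalar-flat K\"ahler ALE orbifold $Y$, with an isometric circle action, such that
\begin{itemize}
\item $Y$ has a singular point $o$ with group $\Gamma$;
\item $Y$ has at most one other singular point, and its group is cyclic;
\item the group at infinity is cyclic or of dihedral type.
\end{itemize}
\end{theorem}

We construct $Y$ with LeBrun's ansatz \cite{L91}, which reduces the problem to the Toda equation $u_{xx}+u_{yy}+(e^u)_{zz}=0$. Boundary value problems for this equation were solved by Li--Liu \cite{LL} and Chang--Liu \cite{CL} in work on Poincar\'e--Einstein metrics. Here we need a solution on $S^2\times(0,\infty)$ with three cone points, one of whose angles changes at $z=1$, and we construct it directly.

\subsection{Outline of paper}
Section \ref{groups} describes the space form groups by Seifert invariants and proves the non-existence statements in Theorem \ref{main}. Section \ref{toda} contains the analysis of the Toda equation. In Section \ref{orbifolds} we prove Theorem \ref{kahler} and show that these orbifolds are unobstructed. The proofs of Theorems \ref{main} and \ref{desing} are completed by gluing in Section \ref{gluing}, which ends with some remarks.

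\section{Space form groups and definite fillings}\label{groups}

\subsection{Seifert invariants}
Fix distinct points $p_0,p_1,p_2,p_3\in\CP^1$, an integer $b$, and fractions $\nu_i=q_i/n_i$ in lowest terms. Let $\Sigma$ be the orbifold $\CP^1$ with points of order $n_i$ at $p_i$, $i=1,2,3$. We write $\langle b;\nu_1,\nu_2,\nu_3\rangle$ for the circle bundle of the orbifold line bundle with divisor $\sum\nu_ip_i-bp_0$. Its total space is a smooth manifold. Put
\begin{equation}
\chi=\frac1{n_1}+\frac1{n_2}+\frac1{n_3}-1,\qquad \eu=b-\nu_1-\nu_2-\nu_3 .
\end{equation}
Every connection form $\theta$ satisfies $\int_\Sigma d\theta=2\pi\eu$.

The following facts are classical \cite{Br,Pi,Scott}. If $\Sigma=S^2/G$ with $G\subset\SO(3)$ finite, and $\eu>0$, then the total space is $S^3/\Gamma$ with its Hopf fibration, for a space form group $\Gamma\subset\U(2)$ with image $G$. We then write $\Gamma=\langle b;\nu_1,\nu_2,\nu_3\rangle$. This group is cyclic exactly when $G$ is. Every non-cyclic space form group in $\U(2)$ has this form with $b\ge2$, $0<\nu_i<1$, and $(n_1,n_2,n_3)$ a permutation of
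\[
(2,2,n),\quad(2,3,3),\quad(2,3,4)\quad\text{or}\quad(2,3,5).
\]
The minimal resolution of $\CC^2/\Gamma$ then has a central $(-b)$-curve and three arms. Read from the center, these are the Hirzebruch--Jung strings of $n_i/q_i$.

The first curve of an arm has self-intersection $-\lceil n_i/q_i\rceil$. Hence
\begin{equation}\label{D4}
\Gamma\text{ has a $D_4$ configuration}\iff b=2\text{ and }\nu_1,\nu_2,\nu_3\ge\tfrac12 .
\end{equation}
Apart from groups of dihedral type, the only solutions are
\begin{equation}\label{list}
\begin{aligned}
T^*&=\langle2;\tfrac12,\tfrac23,\tfrac23\rangle,& O^*&=\langle2;\tfrac12,\tfrac23,\tfrac34\rangle,\\
I^*&=\langle2;\tfrac12,\tfrac23,\tfrac45\rangle,&\qquad \ZZ_7\times I^*&=\langle2;\tfrac12,\tfrac23,\tfrac35\rangle .
\end{aligned}
\end{equation}
In each of these four cases, two of the arms have length at least two.

\subsection{The obstruction}
The first assertion below is \cite[Proposition 4.4]{CP}.

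\begin{proposition}\label{lattice}
Let $\Gamma\subset\U(2)$ have a $D_4$ configuration, and let $N$ be a compact smooth four-manifold with oriented boundary $S^3/\overline\Gamma$ and $b_+(N)=0$. Then $\Gamma$ is not one of the groups \eqref{list}, and $N$ is not simply connected.
\end{proposition}

\begin{proof}
Let $P$ be a regular neighborhood of the exceptional divisor in the minimal resolution of $\CC^2/\Gamma$. Since $S^3/\Gamma$ is a rational homology sphere, the closed manifold $M=N\cup P$ is negative definite. By Donaldson's theorem, which holds for any fundamental group \cite{Do}, $H_2(M)/\text{torsion}$ has an orthogonal basis $\varepsilon_i$ with $\varepsilon_i^2=-1$.

We may assume that the central curve has class $\varepsilon_1-\varepsilon_2$. Each of its three neighbors has the form $\pm\varepsilon_i\pm\varepsilon_j$ and involves exactly one of $\varepsilon_1,\varepsilon_2$. Two of them, say $v_1$ and $v_2$, involve the same one. As $v_1\cdot v_2=0$, they involve the same pair of basis vectors, so $v_1\equiv v_2\pmod 2$.

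For the groups \eqref{list}, one of these two arms contains a second curve. It meets exactly one of $v_1,v_2$, which contradicts the congruence. If $N$ is simply connected, then so is $M$, and $H_2(M)/H_2(P)$ embeds in the torsion-free group $H_2(M,P)\cong H^2(N)$. But $(v_1-v_2)/2$ has order two in this quotient.
\end{proof}

On an ALE four-manifold $X$, the number $b_+(X)$ is the dimension of the space of $L^2$ harmonic self-dual $2$-forms. This follows from \cite{APS} and conformal invariance. Such a form satisfies
\begin{equation}\label{weitz}
\int_X|\nabla\eta|^2+\frac R3|\eta|^2-2\WW^+(\eta,\eta)=0 .
\end{equation}
If $X$ is anti-self-dual with $R\ge0$, then $\eta$ is parallel, hence zero, and $b_+(X)=0$. Proposition \ref{lattice} now gives both ``only if'' statements of Theorem \ref{main}.

\section{The Toda equation}\label{toda}

In this section we construct the solution on which Theorem \ref{kahler} is based. We first describe the flat solutions which serve as its asymptotic models.

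\subsection{The ansatz and the flat models}
Let $h=e^u|d\zeta|^2$ be a family of conformal metrics on a Riemann surface, depending on a real parameter $z$. Here $\zeta=x+iy$ is a local coordinate. We identify conformal metrics with their area forms, and put
\[
T(h)=\big(\Delta u+(e^u)_{zz}\big)\,dx\wedge dy,\qquad \Delta=\partial_x^2+\partial_y^2 .
\]
This is independent of $\zeta$. Suppose that $T(h)=0$, and that $V>0$ solves the linearized equation
\begin{equation}\label{lin}
\Delta V+(Ve^u)_{zz}=0 .
\end{equation}
Then the form
\begin{equation}\label{curv}
\Omega=V_x\,dy\wedge dz+V_y\,dz\wedge dx+(Ve^u)_z\,dx\wedge dy
\end{equation}
is closed. If $\theta$ is a connection form on a circle bundle with $d\theta=\Omega$, then
\begin{equation}\label{ansatz}
g=V(h+dz^2)+V^{-1}\theta^2
\end{equation}
is scalar-flat K\"ahler, and $z$ is a moment map for the circle action \cite{L91}.

For the first model, let $\Gamma=\langle b;\nu_1,\nu_2,\nu_3\rangle$ and let $h_\Sigma$ be a metric of curvature one on $\Sigma$. The flat cone $\CC^2/\Gamma$ is given by
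\begin{equation}\label{cone}
h=z^2h_\Sigma,\qquad V=\frac{\eu}{\chi z}.
\end{equation}

For the second model, let $0<\alpha<1$ and $c>0$, and take the Killing field on $\CC^2$ which rotates $(w_1,w_2)$ with weights $(c\alpha,-c)$. Put $s=c\alpha|w_1|^2/2$ and $t=c|w_2|^2/2$. A moment map is $1+s-t$, and any multiple $\zeta$ of $w_1^{1/\alpha}w_2$ is a local invariant holomorphic function. So for $\ell\in\RR$ we define functions $s,t\ge0$ of $(\zeta,z)$ by
\[
s-t=z-1,\qquad s^{1/\alpha}t=e^\ell|\zeta|^2 .
\]
Computing the lengths of the Killing field and of $d\log\zeta$, we find that the flat metric has the form \eqref{ansatz} with
\begin{equation}\label{saddle}
h=h^\ell:=4\alpha st\,\frac{|d\zeta|^2}{|\zeta|^2},\qquad V=\frac1{2c(\alpha s+t)} .
\end{equation}
In particular $T(h^\ell)=0$. Implicit differentiation gives
\begin{equation}\label{derivs}
\frac{\partial\log(st)}{\partial\ell}=\frac{\partial\log(st)}{\partial\log|\zeta|^2}=\frac{\alpha(s+t)}{\alpha s+t}\in[\alpha,1],
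\qquad
\frac{\partial\log(st)}{\partial z}=-\frac{1-\alpha}{\alpha s+t}.
\end{equation}
Along $\zeta=0$, the metric $h^\ell$ is smooth in $\zeta$ for $z>1$, and smooth in $\zeta^\alpha$ for $z<1$. It satisfies $\Phi_\lambda^*h^\ell=\lambda^2h^\ell$ for the dilations
\[
\Phi_\lambda(\zeta,z)=\big(\lambda^{(1+\alpha)/2\alpha}\zeta,\ 1+\lambda(z-1)\big).
\]

Now let $\Sigma_-$ be the base orbifold of a non-cyclic space form group, with orders $(n_1,n_2,n_3)$. Let $\Sigma_+$ be the same Riemann surface with orders $(m,n_2,n_3)$, where $1\le m<n_1$, and where $n_2=n_3$ if $m=1$. Then $\Sigma_\pm=S^2/G_\pm$. Choose conformal metrics $h_\pm$ of curvature one on $\Sigma_\pm$. Their areas are $2\pi\chi_\pm$. Put
\[
\alpha=\frac m{n_1},\qquad \kappa=\chi_+-\chi_-=\frac1m-\frac1{n_1},\qquad
Q(z)=\frac{\chi_-z^2+\kappa\max(z-1,0)^2}{\chi_+}.
\]
Let
\[
B=\big(\CP^1\times(0,\infty)\big)\setminus\{(p_1,1)\},
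\]
with the orbifold structure whose slices are $\Sigma_-$ for $z<1$ and $\Sigma_+$ for $z>1$. Taking $\zeta$ to be a uniformizing coordinate of $\Sigma_+$ at $p_1$, we regard $h^\ell$ as a smooth solution on the end of $B$ at $(p_1,1)$.

\begin{theorem}\label{todathm}
There is a smooth solution of $T(h)=0$ on the orbifold $B$ such that
\begin{enumerate}
\item[(a)] the slice at height $z$ has area $2\pi\chi_+Q(z)$;
\item[(b)] $h=(Q(z)+O(1))\,h_+$ as $z\to\infty$;
\item[(c)] $h=(1+o(1))\,z^2h_-$ as $z\to0$;
\item[(d)] for some $\ell$, $\lambda^{-2}\Phi_\lambda^*h\to h^\ell$ smoothly on compact sets as $\lambda\to0$.
\end{enumerate}
The error terms in {\rm(b)} and {\rm(c)} keep their order after any number of derivatives along the slices or by $z\partial_z$.
\end{theorem}

\subsection{Comparison and regularity}
The linearized equation has a zeroth order term of no fixed sign, so we use an integral form of the maximum principle. Below, $\zeta$ denotes a coordinate centered at whichever point of $S$ is being considered.

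\begin{lemma}\label{convex}
Let $D$ be the sphere or a closed disc, $S$ a finite set in its interior, and $I$ an open interval. On $(D\setminus S)\times I$, let $w$ be a smooth function and $\gamma$ a smooth family of $2$-forms with the same sign as $w$ at each point. Assume that
\[
\Delta w\,dx\wedge dy+\gamma_{zz}\ge0,\qquad w\le0\text{ on }\partial D\times I .
\]
Near $S$, assume that $w\le C|\log|\zeta||$ and that $\gamma^+$ is dominated by an integrable form, both locally uniformly in $z$, and that $w(\cdot,z)$ is bounded above for almost every $z$. Then $z\mapsto\int_D\gamma^+$ is convex.
\end{lemma}

\begin{proof}
Let $\vartheta_k$ be a cutoff which equals $1$ for $|\zeta|>e^{-k}$, equals $0$ for $|\zeta|<e^{-2k}$, and is a fixed function of $k^{-1}\log|\zeta|$. Then $\int|\Delta\vartheta_k|=O(1/k)$. Kato's inequality, applied on the slices and on the vertical lines, gives
\[
\Delta w^+\ge1_{\{w>0\}}\Delta w,\qquad (\gamma^+)_{zz}\ge1_{\{w>0\}}\gamma_{zz}.
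\]
There is no contribution from $\partial D$, as one sees by using $(w-\epsilon)^+$ and letting $\epsilon\to0$. Hence for $0\le\eta\in C_c^\infty(I)$,
\[
\int_I\eta\int_Dw^+\Delta\vartheta_k+\int_I\eta''\int_D\vartheta_k\gamma^+\ge0 .
\]
The integral $\int_Dw^+\Delta\vartheta_k$ is bounded on the support of $\eta$, and it tends to zero for almost every $z$. Let $k\to\infty$.
\end{proof}

Taking $w=\log(h_1/h_2)$ and $\gamma=h_1-h_2$, we obtain the \emph{comparison principle}. Subject to the conditions near $S$, if $T(h_1)\ge T(h_2)$, if $h_1\le h_2$ on $\partial D\times I$, and if $\int_D(h_1-h_2)^+\to0$ at both ends of $I$, then $h_1\le h_2$.

\begin{lemma}\label{reg}
A bounded smooth solution $u$ of the Toda equation on the complement of a vertical line in a ball extends smoothly to the ball. Its interior $C^k$ norms are bounded in terms of $\sup|u|$.
\end{lemma}

\begin{proof}
The equation $\Delta u+(e^uu_z)_z=0$ is uniformly elliptic and in divergence form. A line in $\RR^3$ has zero capacity, so the Caccioppoli inequality shows that $u$ is a $W^{1,2}_{loc}$ weak solution on the ball. Apply the De Giorgi--Nash and Schauder estimates.
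\end{proof}

\subsection{An approximate problem}
We lift to the round sphere by the covering $S^2\to\Sigma_+$, and write $h=fh_+$. Let $S$ be the preimage of $p_1$, which has $2/(m\chi_+)$ points. At each of them we use a stereographic coordinate $\zeta$, so that $h_+\le4|d\zeta|^2$. For small $r$, let $K_r$ be the complement of the discs $\{|\zeta|<r\}$.

For small $\delta$, choose a smooth radial subharmonic function $L_\delta\ge\log|\zeta|^2$ which equals $\log|\zeta|^2$ for $|\zeta|\ge\delta$. Let $\sigma(z)$ be smooth, with $0\le\sigma\le1$ and $\sigma=0$ for $z\ge2$. Define $Q_\sigma$ by
\[
Q_\sigma''=2-2\kappa\sigma/\chi_+,\qquad Q_\sigma(0)=Q_\sigma'(0)=0,
\]
so that $(\chi_-/\chi_+)z^2\le Q_\sigma\le z^2$. For $\epsilon<1/2$, consider on $S^2\times[\epsilon,1/\epsilon]$ the problem
\begin{equation}\label{approx}
T(h)=-(1-\alpha)\,\sigma(z)\,\Delta L_\delta\,dx\wedge dy,\qquad f=Q_\sigma\ \text{ at }z=\epsilon,\,1/\epsilon .
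\end{equation}
The right side is summed over $S$ and vanishes on $K_\delta$. Since $\int\Delta L_\delta=4\pi$, integration over the slices shows that the mean value of $f$ is $Q_\sigma(z)$ for every $z$.

\begin{proposition}\label{apriori}
There are constants $r_0$ and $C$ such that every smooth solution of \eqref{approx} with $\delta<r_0/2$ satisfies
\begin{equation}\label{upper}
f\le Cz^2\ \text{ on }K_{r_0},\qquad
h\le C(z^2+z)\,e^{-(1-\alpha)L_\delta}|d\zeta|^2\ \text{ for }|\zeta|\le r_0 .
\end{equation}
For each compact interval $J\subset(0,\infty)$ there are $c_J,\delta_J>0$ such that
\begin{equation}\label{lower}
f\ge c_J\ \text{ on }K_{r_0}\times J,
\end{equation}
provided $\delta<\delta_J$ and $J\subset[\epsilon,1/\epsilon]$. None of the constants depends on $\sigma$, $\delta$ or $\epsilon$.
\end{proposition}

\begin{proof}
We begin with a gradient estimate. It is obtained by reflection, as in Ye's work on the Yamabe flow \cite{Ye}. Take a spherical cap of radius $\rho<\pi/2$ contained in $K_\delta$. Let $\iota$ be the inversion in its boundary, and let $D$ be the complementary disc. On $D$ we have $T(\iota^*h)=0\ge T(h)$. Also $\iota^*h=h$ on $\partial D$, and $\iota^*h\le h$ at $z=\epsilon,1/\epsilon$, because $\iota$ contracts the round metric on $D$. By comparison, $\iota^*h\le h$ on $D$ for all $z$. Differentiating along the outward unit normal $\mathbf n$ of the cap gives
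\begin{equation}\label{reflect}
\partial_{\mathbf n}\log f\ge-2\cot\rho .
\end{equation}
Through any point of $K_r$ there are such caps of a fixed radius with any prescribed normal, as long as $\delta<r/2$. Hence on every slice
\begin{equation}\label{grad}
|\nabla\log f|\le C_r\quad\text{on }K_r .
\end{equation}
The mean of $f$ is at most $z^2$, so $f\le C_rz^2$ on $K_r$.

For $z\ge2$, both $h$ and $Q_\sigma h_+$ solve the Toda equation. By Lemma \ref{convex}, $\int|f-Q_\sigma|$ is convex there. It vanishes at $z=1/\epsilon$, so it is at most its value at $z=2$, which is at most $32\pi$. By \eqref{grad}, it follows that $f\le2z^2$ on $K_r$ once $z$ exceeds a constant depending only on $r$. Thus $f\le2(z^2+C_rz)$ on $K_r$ for all $z$.

On the disc $|\zeta|\le r_0$, consider
\[
\bar h=(z^2+C_{r_0}z)\exp\big(-(1-\alpha)L_\delta-\alpha^{-2}|\zeta|^{2\alpha}\big)|d\zeta|^2 .
\]
Fix $r_0<1$ so small that the exponential factor is at least $8$. Then $h\le\bar h$ at $|\zeta|=r_0$ and at $z=\epsilon,1/\epsilon$. For $\zeta\ne0$,
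\[
T(\bar h)\le\big(-(1-\alpha)\Delta L_\delta-4|\zeta|^{2\alpha-2}+2|\zeta|^{2\alpha-2}\big)\,dx\wedge dy\le T(h).
\]
So $h\le\bar h$, which proves \eqref{upper}.

For $z\in J$, \eqref{upper} bounds the area of $\{|\zeta|<r\}$ by $C_Jr^{2\alpha}$. For some $r\le r_0$ depending only on $J$, the set $K_r$ therefore carries at least half of the total area $4\pi Q_\sigma$. Now \eqref{lower} follows from \eqref{grad}.
\end{proof}

\begin{proposition}
If $\delta$ is small enough in terms of $\epsilon$, then \eqref{approx} has a unique smooth solution, and it is $G_+$-invariant.
\end{proposition}

\begin{proof}
Uniqueness, and hence invariance, follows from comparison. For existence, replace $\sigma$ by $\lambda\sigma$ with $0\le\lambda\le1$. At $\lambda=0$ the solution is $f=z^2$. The linearized Dirichlet problem has index zero, and it is injective by Lemma \ref{convex}. So the set of $\lambda$ for which a solution exists is open.

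Proposition \ref{apriori}, with $J=[\epsilon,1/\epsilon]$, bounds $f$ above everywhere and below on $K_{r_0}$, uniformly in $\lambda$. Comparison with a small constant multiple of $|d\zeta|^2$ bounds $f$ below on the remaining discs. The De Giorgi--Nash and Schauder estimates up to the boundary then show that the set is closed.
\end{proof}

\subsection{Proof of Theorem \ref{todathm}}
Take solutions $h_j=f_jh_+$ of \eqref{approx} with $\epsilon_j,\delta_j\to0$, where $\sigma_j=1$ for $z\le1-1/j$ and $\sigma_j=0$ for $z\ge1+1/j$.

\emph{The cone angles.} Let $[z_1,z_2]\subset(0,\infty)$. On $|\zeta|\le r_0$, put
\[
\underline h=\tau(z-z_1)(z_2-z)\exp\big(-(1-a)L_{\delta_j}+|\zeta|^{2\alpha}\big)|d\zeta|^2 .
\]
Here $a=\alpha$ if $z_2<1$, and $a=1$ otherwise. We have
\[
T(\underline h)\ge\big(-(1-a)\Delta L_{\delta_j}+(4\alpha^2-6\tau)|\zeta|^{2\alpha-2}\big)\,dx\wedge dy\ge T(h_j)
\]
for small $\tau$ and large $j$. By \eqref{lower} and comparison, $h_j\ge\underline h$ for some $\tau>0$ independent of $j$.

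Next let $J\subset(z_1,z_2)$ be compact, with $z_1>1$. Choose a smooth function $a(z)\in[\alpha,1]$ which equals $1$ on $J$ and $\alpha$ at $z_1$ and $z_2$. With $\xi=\zeta/r$, put
\[
\bar h=\tau|\xi|^{2a(z)-2}\exp(-|\xi|^\alpha)\,|d\xi|^2,\qquad 0<|\xi|\le1 .
\]
In the coordinate $\xi$, the coefficient of $T(\bar h)$ is at most
\[
-\alpha^2|\xi|^{\alpha-2}+C\tau(1+\log^2|\xi|)\,|\xi|^{2\alpha-2},
\]
which is negative for a small $\tau$ independent of $r$. By \eqref{upper}, $h_j\le Cr^{2\alpha}|\xi|^{2\alpha-2}|d\xi|^2$. For small $r$ we therefore have $h_j\le\bar h$ at $|\xi|=1$ and at $z=z_1,z_2$, and so everywhere when $j$ is large. Thus $f_j$ is uniformly bounded on $S^2\times J$.

By Lemma \ref{reg}, a subsequence converges on $(S^2\setminus S)\times(0,\infty)$ to a $G_+$-invariant solution $h=fh_+$ of $T(h)=0$. Near $S$ it satisfies
\begin{equation}\label{twosided}
\begin{aligned}
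c&\le f\le C|\zeta|^{2\alpha-2}&&\text{for }z>0,\\
c|\zeta|^{2\alpha-2}&\le f&&\text{for }z<1,\\
&\phantom{{}\le{}}f\le C&&\text{for }z>1,
\end{aligned}
\end{equation}
locally uniformly in each range of $z$. So $h$ descends to $B$, with $u$ locally bounded in the uniformizing charts. It is smooth on $B$ by Lemma \ref{reg}. Dominated convergence gives (a).

\emph{The end $z\to\infty$.} Since $f_j$ is bounded at $z=2$, comparison on $(2,1/\epsilon_j)$ gives
\[
Q_{\sigma_j}(z)-Q_{\sigma_j}(2)\le f_j\le Q_{\sigma_j}(z)+C .
\]
Hence $w=\log(f/Q)=O(z^{-2})$. After rescaling an interval $[z,2z]$ to $[1,2]$, $w$ solves a homogeneous linear elliptic equation whose coefficients are bounded in $C^k$ by Lemma \ref{reg}. Its derivatives are then also $O(z^{-2})$, which proves (b).

\emph{The end $z\to0$.} For $z<1$ we lift instead by $S^2\to\Sigma_-$, so that $h$ is a smooth family of metrics on the sphere. Write $h=z^2\varphi\,h_-$. By (a), $\varphi$ has mean value one.

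At $z=1/2$, the inequality $\iota^*h\le h$ holds outside every sufficiently small cap. To see this, take a stereographic coordinate in which the cap is $|\zeta|\le\lambda$, and put $F=|\zeta|^2e^u$. We need $F(\lambda^2/\bar\zeta)\le F(\zeta)$ for $|\zeta|\ge\lambda$. On a fixed small disc this holds because $F$ is radially increasing. Outside that disc it holds because $F(\zeta)\ge c|\zeta|^{-2}$ and $F(\lambda^2/\bar\zeta)\le C\lambda^4|\zeta|^{-2}$.

The area tends to zero as $z\to0$, so comparison extends this inequality to all $z\le1/2$. As in \eqref{reflect}, $|\nabla\log\varphi|$ is uniformly bounded, and hence so is $\log\varphi$. By scaling and Lemma \ref{reg}, all derivatives of $\varphi$ are bounded on the cylinder with coordinate $\log z$.

With primes denoting $z\partial_z$, and $\Delta_-$ the Laplacian of $h_-$, the equation reads
\[
\varphi''+3\varphi'+2\varphi+\Delta_-\log\varphi=2 .
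\]
Let $\psi$ have mean zero and solve $\Delta_-\psi=1-\varphi$. Multiplying by $\psi'$ and integrating, we get
\[
\Big(\int_{S^2}\tfrac12|\nabla\psi'|^2+|\nabla\psi|^2-\varphi\log\varphi\Big)'=-3\int_{S^2}|\nabla\psi'|^2 .
\]
The quantity in parentheses is bounded, so $|\nabla\psi'|^2$ is integrable over the half-cylinder. Any limit $\varphi_\infty$ of translates of $\varphi$ as $z\to0$ is thus independent of $z$, and $\varphi_\infty h_-$ has curvature one. The conformal metrics of curvature one on $S^2$ are parametrized by hyperbolic $3$-space, where the non-cyclic group $G_-$ has just one fixed point. So $\varphi_\infty=1$, and (c) follows.

\emph{The end at $(p_1,1)$.} For $\lambda\le1$ let $U_\lambda=\Phi_\lambda(\{|\zeta|\le r_0,\ |z-1|\le\frac12\})$. By \eqref{derivs} there are optimal constants $\ell_\pm(\lambda)$ with
\[
h^{\ell_-(\lambda)}\le h\le h^{\ell_+(\lambda)}\quad\text{on }\partial U_\lambda .
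\]
By \eqref{derivs} and \eqref{twosided}, the comparison principle applies, so these inequalities hold throughout $U_\lambda$. The functions $\ell_\pm$ are therefore monotone, and have finite limits $\ell_\pm(0)$.

By Lemma \ref{reg}, the solutions $\lambda^{-2}\Phi_\lambda^*h$ subconverge smoothly away from $(0,1)$ as $\lambda\to0$. Any limit lies between $h^{\ell_-(0)}$ and $h^{\ell_+(0)}$, and touches both on $\partial U_1$. By the strong maximum principle it equals both. This proves (d).\qed

\section{Scalar-flat K\"ahler orbifolds}\label{orbifolds}

\subsection{Proof of Theorem \ref{kahler}}\label{construction}
Write $\Gamma=\langle b;\nu_1,\nu_2,\nu_3\rangle$ with $0<\nu_i<1$. Some $n_i$ equals $2$. By \eqref{D4}, after relabeling we have $\nu_2=1/2$ and one of the following three cases holds. In each we choose a fraction $\nu_1'>\nu_1$ with denominator $m<n_1$:
\[
\begin{array}{l|c|c|c}
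\text{case}&\nu_1'&(m,n_2,n_3)&b-\nu_1'-\nu_2-\nu_3\\ \hline
\nu_1<1/2&1/2&(2,2,n_3)&b-1-\nu_3\\
b\ge3,\ n_1\ge3&3/2&(2,2,n_3)&b-2-\nu_3\\
b\ge3,\ n_1=n_3=2&1&(1,2,2)&b-2
\end{array}
\]
The last column is positive, so
\[
\Gamma'=\langle b;\nu_1',\nu_2,\nu_3\rangle
\]
is a space form group. It is of dihedral type in the first two cases and cyclic in the third. Let $\eu_->\eu_+>0$ be the values of $\eu$ for $\Gamma$ and $\Gamma'$, and let $h$ be the solution given by Theorem \ref{todathm} for their base orbifolds $\Sigma_-$ and $\Sigma_+$.

\emph{The function $V$.} There are unique $\beta>0$ and $z_0\in(0,1)$ with
\[
2\beta\chi_-z_0=\eu_-,\qquad 2\beta\kappa(1-z_0)=\eu_--\eu_+ .
\]
Following Tod \cite{Tod}, set
\begin{equation}\label{V}
V=\beta\big(2-(z-z_0)u_z\big).
\end{equation}
This is a smooth function on $B$. It solves \eqref{lin}, as one sees by differentiating the family of solutions $\lambda^2h(z_0+(z-z_0)/\lambda)$ at $\lambda=1$. Theorem \ref{todathm} and \eqref{derivs} give
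\begin{equation}\label{Vasym}
V=\begin{cases}
(1+o(1))\,\eu_-/(\chi_-z)&\text{as }z\to0,\\
(1+O(z^{-1}))\,\eu_+/(\chi_+z)&\text{as }z\to\infty,\\
(1+o(1))\,\beta(1-z_0)(1-\alpha)/(\alpha s+t)&\text{near }(p_1,1).
\end{cases}
\end{equation}
So $V$ is positive near all three ends. Lemma \ref{convex}, with $w=-V$, $\gamma=-Vh$ and $S=\{p_1,p_2,p_3\}$, shows that $V\ge0$. By the strong maximum principle, $V>0$.

\emph{The circle bundle.} The bundles $\langle b;\nu_1,\nu_2,\nu_3\rangle$ and $\langle b;\nu_1',\nu_2,\nu_3\rangle$ agree away from $p_1$. Using the first for $z<1$ and the second for $z>1$, we obtain a circle bundle over $B$ with smooth total space $Y^\circ$. Part (a) of Theorem \ref{todathm} and \eqref{V} give
\[
\int_{\CP^1}Vh=2\pi\big(\eu_-z-(\eu_--\eu_+)\max(z-1,0)\big),\qquad z\ne1 .
\]
Thus the integral of the form \eqref{curv} over a slice is $2\pi\eu_-$ for $z<1$, and $2\pi\eu_+$ for $z>1$. These two slices generate $H_2(B;\RR)$, so there is a connection with $d\theta=\Omega$. Then \eqref{ansatz} is a scalar-flat K\"ahler metric $g$ on $Y^\circ$.

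\emph{The ends.} On each end, $(h,V)$ is asymptotic, with scale-invariant derivatives, to one of the models \eqref{cone} or \eqref{saddle}. The form $\Omega_0$ of the model is dilation-invariant, so it has the same integral as $\Omega$ over a cross-section of the end. It is therefore the curvature of a connection $\theta_0$ on the same bundle. The cross-section has $b_1=0$. Solving on each cross-section, we find a primitive of $\Omega-\Omega_0$ of the same scale-invariant size as this form. After a gauge transformation, this primitive is $\theta-\theta_0$. Hence $g$ is asymptotic, with derivatives, to the model metric $g_0$.

As $z\to\infty$, the model is $\CC^2/\Gamma'$ and the relative error is $O(z^{-1})=O(r^{-2})$, so this end is ALE. As $z\to0$, the model is $\CC^2/\Gamma$. At $(p_1,1)$ the model is flat, and $r^2=|w_1|^2+|w_2|^2$ is a globally defined linear combination of $s$ and $t$ with $\nabla^2r^2=2g_0$. So the model is a flat cone over the level set $r=1$. This level set is Seifert fibered over $S^2$ with at most two exceptional fibers, and hence its fundamental group is cyclic.

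We now use the removable singularity theorem of Ache--Viaclovsky \cite[Theorem 1.8]{AV1}. It states that a Bach-flat metric of constant scalar curvature on a punctured ball in a flat four-dimensional cone extends to a smooth orbifold metric, after a change of coordinates, provided that $\partial^k(g_{ij}-\delta_{ij})=o(r^{-k})$ for all $k\geq0$. Anti-self-dual metrics are Bach-flat. We may therefore add a point $o$ at $z=0$ and a point $o'$ over $(p_1,1)$ to obtain a smooth orbifold $Y$. Its orbifold groups are those of the oriented tangent cones found above. The K\"ahler form is parallel, so it extends as well.\qed

\subsection{Vanishing of $H^2$}
For manifolds, the next result was proved by LeBrun and Maskit using twistor theory \cite[Theorem 4.2]{LM}. We give a direct argument which allows orbifold points.

\begin{proposition}\label{H2}
Every scalar-flat K\"ahler ALE orbifold $(Y,g,\omega)$ of complex dimension two is unobstructed.
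\end{proposition}

\begin{proof}
We may take the end to have order $2$ \cite[Theorem 1.2]{AV1}. First, a holomorphic tensor field $\Psi$ which tends to zero at infinity must vanish. Otherwise, for large $r_1$ and then large $A$, the function $\log|\Psi|^2-A/r$ has an interior maximum on $\{r\ge r_1\}$. On the complex line tangent to the level set of $r$ at that point, its complex Hessian is at least $cAr^{-3}-Cr^{-4}>0$, which is impossible.

By conformal invariance and elliptic estimates, an element of $H^2$ of the compactification gives a section $Z$ of $S^2_0(\Lambda^2_+)$ on $Y$ with $\DD^*Z=0$ and $|\nabla^kZ|=O(r^{-4-k})$. This decay justifies the integrations by parts below.

A K\"ahler metric satisfies $\WW^+=\frac R8(\omega\otimes\omega)_0$. At a scalar-flat metric, the variation of $R$ in the direction $i\partial\bar\partial\phi$ is a nonzero multiple of $\mathcal L\phi$, where $\mathcal L=(\bar\partial\nabla^{1,0})^*\bar\partial\nabla^{1,0}$. Pairing $Z$ with these variations for compactly supported $\phi$, we find that $f=Z(\omega,\omega)$ satisfies $\mathcal Lf=0$. So $\nabla^{1,0}f$ is holomorphic, and $f=0$.

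Up to a constant, $(\DD^*Z)_{ij}=\nabla^k\nabla^lZ_{ikjl}+\frac12R^{kl}Z_{ikjl}$. Regard $Z$ as a $\Lambda^2_+$-valued $2$-form, and identify $S^2_0(T^*Y)$ with $\Lambda^2_-\otimes\Lambda^2_+$. The equation becomes
\begin{equation}\label{adjoint}
d^-_\nabla\delta_\nabla Z+c\,\rho\otimes Z(\omega)=0,
\end{equation}
where $\rho$ is the Ricci form and $c$ is a constant. Let $\eta=Z(\omega)$. Since $f=0$, the $\omega$-component of \eqref{adjoint} says that $d^-\delta\eta=0$. The exact form $d\delta\eta$ is then self-dual, so it vanishes by Stokes' theorem. Hence $\eta$ is harmonic, and $\eta=0$ by \eqref{weitz}.

It follows that $Z=q+\bar q$, where $q$ is a $(2,0)$-form with values in the canonical bundle $K$. The $K$-valued $(1,0)$-form $\Psi=\delta_\nabla q=\partial^*q$ satisfies $d_\nabla^-\Psi=0$, so $\bar\partial\Psi$ has no primitive part. Its trace is a multiple of $\partial^*\partial^*q=0$. Thus $\Psi$ is holomorphic, and $\Psi=0$. This means that $q$ is holomorphic, so $q=0$.
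\end{proof}

\section{Gluing constructions}\label{gluing}

\subsection{Orbifold connected sums}
We use the gluing theorem of Donaldson--Friedman and Floer \cite{DF,Fl}, in the orbifold form due to LeBrun--Singer, Kovalev--Singer and Ache--Viaclovsky \cite{LS,KS,AV2}. Since we apply it repeatedly, we recall why its hypotheses are preserved.

\begin{theorem}\label{glue}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be compact unobstructed anti-self-dual orbifolds, with points $p_1$ and $p_2$ whose groups are $\Gamma$ and $\overline\Gamma$. For large $T$, their connected sum at these points carries unobstructed anti-self-dual metrics $g_T$, whose conformal classes converge to $[g_i]$ smoothly on compact subsets of $M_i\setminus\{p_i\}$. If $g_1$ and $g_2$ have positive Yamabe constant, so does $g_T$.
\end{theorem}

\begin{proof}
Give $M_i\setminus\{p_i\}$ a conformal metric which is exponentially asymptotic to the round cylinder, and join the two pieces by a neck of length $T$. The resulting metrics $g_T'$ have uniformly bounded geometry, and $\WW^+(g_T')$ is exponentially small in every Sobolev norm.

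The operator $\DD^*$ has injective symbol. By \cite[Section 1.1]{AV2}, it has no indicial root with real part in $(-2,2)$, and an $L^2$ solution of $\DD^*Z=0$ on either piece is $O(e^{-2t})$ along the cylinder. Such a solution is bounded with respect to $g_i$, so it extends across $p_i$ and vanishes. Hence
\begin{equation}\label{coercive}
\|Z\|_{W^{2,2}}\le C\|\DD^*Z\|_{L^2}
\end{equation}
on each piece. Using cutoffs with derivatives $O(1/T)$, we get \eqref{coercive} for $g_T'$, with $C$ independent of $T$. The elliptic operators $\DD\DD^*$ thus have uniformly bounded inverses. The implicit function theorem gives an exponentially small $Z$ for which $g_T=g_T'+\DD^*Z$ is anti-self-dual. The estimate \eqref{coercive} survives this perturbation, so $g_T$ is unobstructed.

If the Yamabe constants are positive, then $\int6|\nabla\phi|^2+R\phi^2\ge c\|\phi\|^2_{W^{1,2}}$ on each piece, because the left side controls $\|\phi\|_{L^4}^2$ and $R\to6$ along the end. This inequality passes to $g_T$ in the same way.
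\end{proof}

Calderbank and Singer constructed scalar-flat K\"ahler ALE metrics on the minimal resolutions of all cyclic quotient singularities \cite{CS}. These are simply connected, and unobstructed by Proposition \ref{H2}. With Theorem \ref{glue} we can therefore \emph{resolve} any cyclic singular point, without changing the fundamental group of the underlying space.

The next construction is due to Lock and Viaclovsky \cite{LVs,LVq}. We repeat it because we need to know the fundamental groups precisely.

\begin{proposition}\label{known}
Let $\Gamma\subset\U(2)$ be a space form group with image $G\subset\SO(3)$.
\begin{enumerate}
\item There is a simply connected, unobstructed, scalar-flat anti-self-dual ALE manifold with group $\Gamma$.
\item Suppose that $G$ is dihedral, and let $\Gamma_0\subset\Gamma$ be the preimage of any cyclic subgroup of index two in $G$. There is an unobstructed scalar-flat anti-self-dual ALE manifold $X$ with group $\overline\Gamma$, for which the inclusion of the end induces an isomorphism $\Gamma/\Gamma_0\cong\pi_1(X)$.
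\end{enumerate}
\end{proposition}

\begin{proof}
Let $H=\Gamma$ in case (1), and $H=\overline\Gamma$ in case (2). In case (2), $H$ acts on $\Lambda^2_+$ through $G$. We give $\RR^4$ the complex structure lying on the axis of the chosen cyclic subgroup. The elements of $\overline{\Gamma_0}$ are then unitary, and the other elements of $H$ are anti-unitary.

Let $\ZZ_k$ be the group of scalar matrices in $H$. LeBrun's scalar-flat K\"ahler ALE metric on $\mathcal O(-k)$ \cite{L88} is invariant under all unitary and anti-unitary maps. So $H/\ZZ_k$ acts isometrically, and freely away from the zero section. A nontrivial unitary element of $H/\ZZ_k$ has exactly two fixed points. An anti-unitary element has none: otherwise it would act as a reflection on a complex line in $\CC^2$, and would fix a point of $S^3$.

The quotient is thus an ALE orbifold with group $H$ and isolated cyclic singularities. It is unobstructed, as a finite quotient of an unobstructed space. The fundamental group of its underlying space is $H/\ZZ_k$ modulo the subgroup generated by elements with fixed points \cite{Ar}. This is trivial in case (1), and is $\Gamma/\Gamma_0$ in case (2). Now compactify, resolve the interior singular points, and take the conformal blow-up at the point at infinity.
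\end{proof}

\subsection{Proof of Theorem \ref{main}}
Non-existence was proved in Section \ref{groups}. By Proposition \ref{known} and \eqref{list}, it remains to construct a simply connected unobstructed example with group $\overline\Gamma$, when $\Gamma\subset\U(2)$ is non-cyclic and has no $D_4$ configuration.

Let $Y$ be the orbifold of Section \ref{construction}. Its compactification $\hat Y$ has positive Yamabe constant, and it is unobstructed by Proposition \ref{H2}. Its singular points are among $o$, $o'$ and $\infty$, whose groups are $\Gamma$, a cyclic group, and $\overline{\Gamma'}$.

Since $\Gamma'$ is cyclic or of dihedral type, Proposition \ref{known} provides an unobstructed ALE manifold $X'$ with group $\overline{\Gamma'}$. In the cyclic case we take $X'$ simply connected. In the dihedral case the base has orders $(2,2,n_3)$, and we take for the cyclic subgroup of index two the isotropy group over $p_3$.

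Resolve $o'$, and use Theorem \ref{glue} to attach the compactification of $X'$ at $\infty$. The result is a compact unobstructed anti-self-dual orbifold of positive Yamabe constant whose only singular point is $o$. Its conformal blow-up $X$ at $o$ is a scalar-flat anti-self-dual ALE manifold with group $\overline\Gamma$.

Finally we compute $\pi_1(X)$. The fundamental group of the underlying space of $Y\setminus\{o\}$ is generated by a regular fiber and by lifts $x_1,x_2,x_3$ of loops about $p_1,p_2,p_3$, where $x_1x_2x_3$ is a power of the fiber. The fiber and $x_1$ can be moved into a contractible neighborhood of $o'$, so this group is generated by $x_3$. The group $\pi_1(X')$ is a quotient of the fundamental group of the neck along which $X'$ is attached, and by our choice $x_3$ is trivial in it. By van Kampen's theorem, $X$ is simply connected.\qed

\subsection{Proof of Theorem \ref{desing}}
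For (1), apply Theorem \ref{glue} at each singular point in turn, attaching the compactification of the ALE manifold given by Theorem \ref{main}, and let the lengths of the necks tend to infinity.

For (2), let $p$ be a point with exceptional group, and let $N_j\subset M_j$ be the manifold which replaces a ball about $p$. By Proposition \ref{lattice}, $b_+(N_j)>0$. Then $b_+(M_j)>0$, so by \eqref{weitz} the Yamabe constant of $g_j$ is not positive.

Suppose that the desingularization is noncollapsed. Let $r$ be the distance from $p$, and fix a small $\rho>0$. Let $U\subset M_j$ be the region containing $N_j$ and bounded by $r=2\rho$. Attach the exterior of the flat cone to $U$, interpolating between the two metrics on $\rho<r<2\rho$ in normal coordinates. For large $j$ we obtain an ALE manifold $X$ which is flat outside $U$, with
\[
\tfrac R3-2\WW^+\ge-C,\qquad \mathrm{Vol}(U)\le C\rho^4 .
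\]
Here and below, $C$ is independent of $\rho$.

By H\"older's inequality, the Sobolev inequality on $M_j$ gives $\|\phi\|_{L^4}\le C\|\nabla\phi\|_{L^2}$ for $\phi$ supported in $U$. The same inequality holds on $\{r>\rho\}$ for all decaying functions, and so, by a cutoff argument, on all of $X$. If $\eta$ is an $L^2$ harmonic self-dual form, then \eqref{weitz} gives
\[
\|\eta\|_{L^4}^2\le C\|\nabla\eta\|_{L^2}^2\le C\int_U|\eta|^2\le C\rho^2\|\eta\|_{L^4}^2 .
\]
For small $\rho$ this forces $\eta=0$. So $b_+(N_j)=0$, a contradiction.\qed

\subsection{Final remarks}
Because $V$ has the form \eqref{V}, the metric $(z-z_0)^{-2}g$ on $Y$ is Einstein away from the hypersurface $z=z_0$ \cite{Tod}. The orbifolds $\hat Y$, which have three circle-fixed points, may thus be viewed as non-toric relatives of Bryant's Bochner--K\"ahler weighted projective planes \cite{Bry}, whose deformations were studied in \cite{LVc}.

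Theorem \ref{main} concerns spaces with one end. By taking connected sums of the compactifications, any finite list of non-exceptional groups can be realized by the ends of a single scalar-flat anti-self-dual manifold. An exceptional group can also appear when there are several ends, as the quotient of the four-dimensional Schwarzschild metric by $I^*$ shows. We have not determined which lists containing exceptional groups occur.

\end{document}
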